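# Integral divisibility of the Miller–Morita–Mumford classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the maximal divisor of every polynomial in the Miller–Morita–Mumford classes in the integral cohomology of the stable mapping class group, torsion included. For the classes $\kappa_n$ themselves this proves a conjecture of Galatius. We also compute the integral cohomology ring modulo torsion, including its structure at the prime 2.

**Keywords.** Mapping class group, surface bundles, complex cobordism, Bernoulli numbers.

**MR classification.** 57R20, 55P47, 55N22.

## 1. Introduction and results

By a surface bundle we mean a smooth bundle $\pi:E\to B$ of closed oriented surfaces over a CW complex. Its vertical tangent bundle $T$ is a complex line bundle. If $e$ is the Euler class of $T$, the Miller–Morita–Mumford classes are
$$\kappa_n=\pi_!(e^{n+1})\in H^{2n}(B;\mathbb Z).$$
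For $n\ge1$ they define classes for the stable mapping class group $\Gamma_\infty$. By the theorem of Madsen and Weiss [MW], the quotient
$$H^*_{free}(B\Gamma_\infty)=H^*(B\Gamma_\infty;\mathbb Z)/\mathrm{Torsion}$$
is a lattice in $\mathbb Q[\kappa_1,\kappa_2,\dots]$.

We index the Bernoulli numbers by $x/(e^x-1)=\sum B_jx^j/j!$ and put $\beta_n=B_{n+1}/(n+1)$ for $n\geq 1$. Let $D_n$ be the denominator of $\beta_n$ when $n$ is odd, and let $D_n=2$ when $n$ is even. By von Staudt's theorem,
$$\nu_p(D_n)=\begin{cases}1+\nu_p(n+1)&\text{if }(p-1)\mid(n+1),\\0&\text{otherwise.}\end{cases}\tag{1.1}$$

Galatius, Madsen and Tillmann [GMT] proved that $D_n$ is the maximal divisor of $\kappa_n$ modulo torsion. They expected the same in integral cohomology [GMT, Remark 1.3], and the required divisibility was conjectured by Galatius [G]. If $p$ divides $D_n$, then $p$ divides $\kappa_n$ [GMT], and the same holds for $p^2$ [G]. These results leave open the cases where $D_n$ is divisible by the cube of a prime, for instance $n\equiv3 \pmod 4$. Madsen's integral Riemann–Roch theorem [Ma] writes an odd class $\kappa_n$ as a multiple of $D_n$ plus a torsion class, but does not decide whether that torsion class is divisible.

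**Theorem 1.1.** *For every $n\ge1$ and every surface bundle, $\kappa_n$ is divisible by $D_n$ in $H^{2n}(B;\mathbb Z)$. The maximal divisor of $\kappa_n$ in $H^{2n}(B\Gamma_\infty;\mathbb Z)$ is exactly $D_n$.*

To treat polynomials in the $\kappa_n$ we first need the lattice itself. In [GMT, Theorem 1.5] it is identified with $H^*(BU)$ at odd primes and shown not to be polynomial at 2, where its structure is left open. Let $\Lambda\subset\mathbb Q[\kappa_1,\kappa_2,\dots]$ be the subring generated by the coefficients of the two series
$$\exp\Big(\sum_{n\ge1}\kappa_n\frac{t^n}n\Big),\qquad \exp\Big(\sum_{n\ge1}\beta_n\kappa_n\frac{t^n}n\Big).$$
Write $\mathrm{DP}[\,\cdot\,]$ for a divided power algebra on primitive generators.

**Theorem 1.2.** *We have $H^*_{free}(B\Gamma_\infty)=\Lambda$. Equivalently, this ring is generated by the Chern classes of the bundles of holomorphic 1-forms and of holomorphic quadratic differentials. There is an isomorphism of Hopf algebras*
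$$H^*_{free}(B\Gamma_\infty)\otimes\mathbb Z_{(2)}\cong \mathrm{DP}[\tau_1,\tau_3,\tau_5,\dots]\otimes H^*(BSp;\mathbb Z_{(2)}),\qquad \tau_m=\beta_m\kappa_m .$$

Our last theorem says that torsion never affects the divisibility of a polynomial in the $\kappa_n$. It therefore determines all relations among these classes with coefficients in any $\mathbb Z/N$.

**Theorem 1.3.** *Let $P\in\mathbb Z[\kappa_1,\kappa_2,\dots]$ be homogeneous and let $N\ge1$. The following are equivalent.*

(a) *$P$ is divisible by $N$ in $H^*(B;\mathbb Z)$ for every surface bundle.*

(b) *$P$ is divisible by $N$ in $H^*(B\Gamma_\infty;\mathbb Z)$.*

(c) *$P$ is divisible by $N$ in $H^*_{free}(B\Gamma_\infty)$.*

(d) *$P/N\in\Lambda$.*

**Corollary 1.4.** *The maximal divisor of $\prod_n\kappa_n^{k_n}$ in $H^*(B\Gamma_\infty;\mathbb Z)$ is*
$$\prod_n D_n^{k_n}\cdot\prod_{n\ \mathrm{odd}}2^{\nu_2(k_n!)}.$$

**Remark 1.5.** The proof of Theorem 1.1 also gives divisibility by $D_n$ in integral Chow groups, in characteristic zero. See Corollary 3.4.

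The proof of Theorem 1.1, in Section 3, regards $\pi$ as an element of $MU^{-2}(B)$. This element and the Landweber–Novikov operations on it are also studied by Randal-Williams [R]. We construct a stable operation from $MU$ to cohomology mod $D_n$ that takes this element to $\kappa_n$, but vanishes on all classes of degree $-2$ on spaces. That instability should force the divisibility is the idea of [G], where it is implemented with secondary Steenrod operations. Here the Ravenel–Wilson theorem turns it into a question of commutative algebra, which we solve by induction on $\nu_p(n+1)$.

Section 4 contains some facts about finite coverings and Riemann–Roch formulas, essentially from [EK], [FM] and [Ma], with short proofs. In Section 5 we combine them with Theorem 1.1 and the main theorem of [GMT] to prove the remaining results.

## 2. Complex cobordism and earlier results

### 2.1. The Madsen–Tillmann spectrum

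Let $MT=\mathbb CP^\infty_{-1}$ be the Thom spectrum of minus the canonical line bundle, with Thom class $u\in H^{-2}(MT;\mathbb Z)$. For any spectrum $X$, write $\sigma^*:H^*(X)\to H^*(\Omega^\infty X)$ and $\sigma_*$ for the cohomology and homology suspensions.

The Pontryagin–Thom construction assigns to a surface bundle a map $\alpha:B\to\Omega^\infty MT$ with
$$\kappa_n=\alpha^*\sigma^*(e^{n+1}u).\tag{2.1}$$
There is a map $\omega:\Omega^\infty MT\to Q(\mathbb CP^\infty_+)$ such that $\omega\alpha$ is adjoint to the Becker–Gottlieb transfer followed by the classifying map of $T$. In particular $\kappa_n=\mathrm{trf}(e^n)$. See [GMT, §§2–3] for these facts. The universal classes $\kappa_n$, $n\ge1$, are primitive, and hence invariant under translation between components.

**Theorem 2.1** ([MW]). *The map $\alpha:B\Gamma_\infty\to\Omega^\infty_0MT$ is an integral homology isomorphism.*

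**Theorem 2.2** ([GMT, Theorem 1.1]). *The class $\kappa_n/D_n$ is an indivisible element of $H^{2n}_{free}(B\Gamma_\infty)$.*

### 2.2. The spaces representing complex cobordism

Write
$$\mathbb H=H_*(MU;\mathbb Z)=\mathbb Z[b_1,b_2,\dots],\qquad b_0=1,\qquad b(x)=\sum_{i\ge0}b_ix^{i+1}.$$
The Hurewicz map identifies $\mathbb L=\pi_*MU$ with the subring generated by the coefficients of $b(b^{-1}(x)+b^{-1}(y))$. Put $\underline{MU}_j=\Omega^\infty\Sigma^jMU$.

**Theorem 2.3** ([W], [RW]). *The integral homology of $\underline{MU}_{2j}$ is free abelian and concentrated in even degrees, for all $j\in\mathbb Z$. The Hopf ring $H_*(\underline{MU}_{2*})$ is generated by the classes $[a]\in H_0$, for $a\in\mathbb L$, and by the images $\mathbf b_i\in H_{2i}(\underline{MU}_2)$ of the standard generators of $H_{2i}(\mathbb CP^\infty)$.*

For $n\ge1$, let $U_n\subset\mathbb H$ be the $\mathbb L$-submodule generated by the products
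$$b_{n_1-1}\cdots b_{n_r-1},\qquad n_i\ge1,\quad n_1+\dots+n_r=n.$$
In positive degrees, $\sigma_*$ is invariant under translation and kills Pontryagin products of elements of positive degree. It takes $[a]\circ\mathbf b_{n_1}\circ\dots\circ\mathbf b_{n_r}$ to $a\,b_{n_1-1}\cdots b_{n_r-1}$. Theorem 2.3 therefore gives
$$\sigma_*H_{2n}(\underline{MU}_{-2};\mathbb Z)\subset U_n\cap\mathbb H_{2n+2}.\tag{2.2}$$

### 2.3. Witt vectors

Let $\mathrm{Sym}=H^*(BU;\mathbb Z)$ be the ring of symmetric functions, with power sums $s_n$. For a prime $p$, let
$$W_d=\mathbb Z_{(p)}[a_0,a_1,\dots],\qquad \deg a_j=2p^jd,$$
be the Hopf algebra in which the ghost components $w_j=\sum_{i\le j}p^ia_i^{p^{j-i}}$ are primitive. By [Hu],
$$\mathrm{Sym}\otimes\mathbb Z_{(p)}=\bigotimes_{p\nmid m}W_m,\qquad w_j=s_{p^jm}\ \text{ in the factor }W_m.\tag{2.3}$$
The algebra $H_*(BU;\mathbb F_p)$ has one polynomial generator in each positive even degree. It follows that the primitives of $W_d\otimes\mathbb F_p$ are spanned by the elements $w_j=a_0^{p^j}$.

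We also use the series
$$\sum_k\gamma_kt^k=\exp\Big(\sum_j w_jt^{p^j}/p^j\Big).$$
It is a product of Artin–Hasse exponentials, so $\gamma_k\in W_d$. The cycle index formula for the symmetric group $\Sigma_k$ shows that
$$k!\,\gamma_k\equiv w_0^k\quad\text{modulo the ideal }(w_1,w_2,\dots)\text{ of }W_d.\tag{2.4}$$

## 3. Proof of Theorem 1.1

### 3.1. Reduction to algebra

Let $\xi:MT\to\Sigma^{-2}MU$ be the cobordism Thom class. Its image in cohomology with coefficients in $\mathbb H$ is $u\cdot e/b(e)$. Hence $\xi_*$ takes the generator of $H_{2n}(MT)$ dual to $e^{n+1}u$ to
$$\delta_n=\text{the coefficient of }x^{n+1}\text{ in }x/b(x),\qquad\delta_n\in\mathbb H_{2n+2}.$$
Up to a factorial, $\delta_n$ is one of Miller's universal Bernoulli numbers [Mi].

**Proposition 3.1.** *Let $p$ be a prime with $(p-1)\mid(n+1)$, and put $\nu=\nu_p(n+1)$. Then*
$$p^\nu\delta_n\notin U_n+p^{\nu+1}\mathbb H.$$

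*Proof of Theorem 1.1, assuming Proposition 3.1.* The proposition says that $\delta_n$ has order $p^{\nu+1}$ in $\mathbb H/(U_n+p^{\nu+1}\mathbb H)$. The ring $\mathbb Z/p^{\nu+1}$ is injective as a module over itself, so this quotient has a homomorphism to $\mathbb Z/p^{\nu+1}$ taking $\delta_n$ to 1. Combining the primes in (1.1), we obtain
$$\theta:\mathbb H_{2n+2}\to\mathbb Z/D_n,\qquad\theta(\delta_n)=1,\qquad\theta(U_n\cap\mathbb H_{2n+2})=0.\tag{3.1}$$

Regard $\theta$ as an element of $H^{2n}(\Sigma^{-2}MU;\mathbb Z/D_n)$. Then $\xi^*\theta=e^{n+1}u$. Since $\underline{MU}_{-2}$ has no odd homology, the class $\sigma^*\theta$ is determined by its values on $H_{2n}(\underline{MU}_{-2};\mathbb Z)$. These vanish by (2.2), so $\sigma^*\theta=0$. By (2.1),
$$\kappa_n=\alpha^*\sigma^*\xi^*\theta=\alpha^*(\Omega^\infty\xi)^*\sigma^*\theta=0\quad\text{in }H^{2n}(B;\mathbb Z/D_n).$$
Thus $D_n$ divides $\kappa_n$ in integral cohomology. The same argument applies to $B\Gamma_\infty$, where Theorem 2.2 excludes any larger divisor. $\square$

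### 3.2. A ring in characteristic $p$

Define
$$R=\mathbb F_p[v_0,v_1,\dots,h_0,h_1,\dots]/(r_1,r_2,\dots),\qquad r_k=\sum_{i+j=k}v_ih_j^{p^i}.$$
The $r_k$ are the leading terms of the main relation of [RW], and related rings occur in [Go]. Note that $r_0=v_0h_0$ is not set equal to zero.

After $h_0$ is inverted, the relation $r_k$ can be solved for $v_k$. Hence
$$R[h_0^{-1}]=\mathbb F_p[v_0,h_0^{\pm1},h_1,h_2,\dots].$$

**Lemma 3.2.** *The map $R\to R[h_0^{-1}]$ is injective. In particular, $R$ is a domain.*

*Proof.* It suffices to show, for each $K$, that $r_1,\dots,r_K,h_0$ is a regular sequence in $\mathbb F_p[v_0,\dots,v_K,h_0,\dots,h_K]$. These elements are homogeneous for the positive grading $\deg v_i=1$, $\deg h_j=p^j$. So we need only show that their common zero set over $\overline{\mathbb F}_p$ has codimension at least $K+1$.

At a common zero, let $a$ be the number of initial $v_i$ that vanish, and let $c\ge1$ be the number of initial $h_j$ that vanish. If $a+c\le K$, then $r_{a+c}=v_ah_c^{p^a}\neq0$, a contradiction. Thus the zero set is covered by finitely many coordinate subspaces of codimension at least $K+1$. $\square$

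Put $h(x)=\sum_jh_jx^{p^j}$, and define $\mu_N\in R[h_0^{-1}]$ by
$$x/h(x)=\sum_{N\ge0}\mu_Nx^N .$$

**Lemma 3.3.** *If $N\ge1$ and $(p-1)\mid N$, then $v_0^{\nu_p(N)}\mu_N\notin R$.*

*Proof.* We first show that $\mu_N\notin R$ whenever $(p-1)\mid N$. Grade $R$ by the number of factors $v_i$. The part of degree zero is $\mathbb F_p[h_0,h_1,\dots]$. The element $\mu_N$ has degree zero for this grading, and it is a homogeneous Laurent polynomial of total degree $-1$ in the $h_j$. It is nonzero, because setting $h_0=h_1=1$ and $h_j=0$ for $j>1$ turns $x/h(x)$ into $1/(1+x^{p-1})$. So $\mu_N\notin R$.

It now suffices to prove, for all $k\ge0$, the implication
$$v_0^{k+1}\mu_{pN}\in R\ \Longrightarrow\ v_0^k\mu_N\in R.\tag{3.2}$$
Consider the series
$$z(x)=\sum_{i\ge0}v_ih(x)^{p^i-1}=\sum_Nz_Nx^N\in R[[x]].$$
We have $z(x)h(x)=\sum_{k\ge0}r_kx^{p^k}=v_0h_0x$, and therefore $z_N=v_0h_0\mu_N$.

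The substitution $v_i\mapsto v_i$, $h_0\mapsto0$, $h_{j+1}\mapsto h_j$ takes $r_k$ to $r_{k-1}$ for $k\ge1$. It thus defines a homomorphism
$$S:R/(h_0)\longrightarrow R/(v_0h_0).$$
This homomorphism takes $h(x)$ to $h(x^p)$. Hence it takes $z(x)$ to $z(x^p)$, and $S(z_{pN})=z_N$.

Suppose that $v_0^{k+1}\mu_{pN}\in R$. Then $v_0^kz_{pN}=h_0v_0^{k+1}\mu_{pN}$ lies in $h_0R$. Applying $S$, we find that $v_0^kz_N=v_0h_0\cdot v_0^k\mu_N$ lies in $v_0h_0R$. Cancelling $v_0h_0$ in the domain $R[h_0^{-1}]$ proves (3.2). $\square$

### 3.3. Proof of Proposition 3.1

We use the universal $p$-typical formal group law; see [Ra, A2.1–A2.2]. Let
$$A=\mathbb Z_{(p)}[\ell_1,\ell_2,\dots],\qquad \ell_0=1,\qquad\log x=\sum_i\ell_ix^{p^i}.$$
Let $\exp$ be the inverse series and $F(x,y)=\exp(\log x+\log y)$. The Araki generators $\tilde v_i\in A$, with $\tilde v_0=p$, satisfy
$$[p](x)=\sum\nolimits^F_{i\ge0}\tilde v_ix^{p^i},\qquad p\ell_k=\sum_{i+j=k}\ell_i\tilde v_j^{\,p^i}.$$
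The coefficients of $F$ lie in $V=\mathbb Z_{(p)}[\tilde v_1,\tilde v_2,\dots]$.

Let $I\subset V$ be the ideal $(\tilde v_0,\tilde v_1,\dots)$. The second formula shows by induction that $I\subset pA$. In particular $F(x,y)\equiv x+y$ modulo $pA$. Let $\rho:\mathbb H\to A$ be the ring map taking $b(x)$ to $\exp x$. Then $\rho(\mathbb L)\subset V$.

Define $y_j\in A$ by $y_0=1$ and $\sum_{i+j=k}\ell_iy_j^{p^i}=0$ for $k\ge1$. Then $A=\mathbb Z_{(p)}[y_1,y_2,\dots]$. Taking logarithms shows that $\exp x=\sum^F_jy_jx^{p^j}$.

Introduce a variable $t$, put $\tilde h_j=y_jt^{p^j}$, and let $\mathcal U\subset A[t]$ be the $V$-subalgebra generated by the $\tilde h_j$, $j\geq 0$. We have
$$\exp(tx)=\sum\nolimits^F_j\tilde h_jx^{p^j}\in\mathcal U[[x]].\tag{3.3}$$
Hence $\rho(b_{i-1})t^i\in\mathcal U$ for all $i\ge1$, and so
$$\rho(U_n)\,t^n\subset\mathcal U.\tag{3.4}$$

We next compare the $I$-adic filtration of $\mathcal U$ with the $p$-adic filtration of $A[t]$. By (3.3), the identity $[p](\exp(tx))=\exp(ptx)$ reads
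$$\sum\nolimits^F_{i,j}\tilde v_i\tilde h_j^{p^i}x^{p^{i+j}}=\sum\nolimits^F_jp^{p^j}\tilde h_jx^{p^j}.$$
Every summand has its coefficient in $I\mathcal U$, so the formal sums agree with ordinary sums modulo $I^2\mathcal U$. For $k\ge1$ we have $p^{p^k}\in I^2$. Comparing coefficients of $x^{p^k}$ therefore gives
$$\sum_{i+j=k}\tilde v_i\tilde h_j^{p^i}\in I^2\mathcal U\qquad(k\ge1).$$

Send $v_i$ to the class of $\tilde v_i$ in degree one, and $h_j$ to the class of $\tilde h_j$ in degree zero. This defines the first of the graded homomorphisms
$$R\longrightarrow\bigoplus_k I^k\mathcal U/I^{k+1}\mathcal U\longrightarrow\bigoplus_kp^kA[t]/p^{k+1}A[t]=\mathbb F_p[v_0,t,y_1,y_2,\dots],\tag{3.5}$$
where $v_0$ on the right denotes the class of $p$. The first map is surjective. The composite $\iota$ satisfies
$$\iota(v_0)=v_0,\qquad\iota(h_0)=t,\qquad\iota(h_j)=y_jt^{p^j}.$$
It becomes an isomorphism when $h_0$ and $t$ are inverted, so it is injective by Lemma 3.2. Thus the first map in (3.5) is bijective and the second is injective. Induction on $k$ now gives
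$$\mathcal U\cap p^kA[t]=I^k\mathcal U.\tag{3.6}$$

Modulo $p$, formula (3.3) says that $\exp(tx)=\iota(h(x))$. Consequently $\iota(\mu_{n+1})$ is the reduction of $\rho(\delta_n)t^n$.

Suppose, contrary to the proposition, that some $a\in U_n$ is congruent to $p^\nu\delta_n$ modulo $p^{\nu+1}\mathbb H$. By (3.4) and (3.6), the element $\rho(a)t^n$ lies in $I^\nu\mathcal U$. Its class in $I^\nu\mathcal U/I^{\nu+1}\mathcal U$ is an element of $R$ whose image under $\iota$ is $\iota(v_0^\nu\mu_{n+1})$. Hence $v_0^\nu\mu_{n+1}\in R$, contradicting Lemma 3.3. $\square$

### 3.4. Families of algebraic curves

**Corollary 3.4.** *Let $\pi:C\to X$ be a smooth projective family of curves, with $X$ smooth and quasi-projective over a field of characteristic zero. Then $\pi_*(c_1(T_\pi)^{n+1})$ is divisible by $D_n$ in $CH^n(X)$ for all $n\geq1$.*

*Proof.* Let $\Omega^*\to CH^*\otimes\mathbb H$ be the multiplicative operation on algebraic cobordism that takes the first Chern class of a line bundle to $b(c_1)$. Composing its codimension $n$ part with the map $\theta$ of (3.1) gives an additive operation $\Omega^{-1}\to CH^n/D_n$. By the Riemann–Roch formula for multiplicative operations, its value on $[\pi]$ is
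$$\theta(\delta_n)\,\pi_*(c_1(T_\pi)^{n+1})=\pi_*(c_1(T_\pi)^{n+1}).$$

On $(\mathbb P^\infty)^r$, its values are obtained by applying $\theta$ to the coefficients of the monomials of degree $n$ in series $a\,b(x_1)^{i_1}\cdots b(x_r)^{i_r}$, with $a\in\mathbb L$. These coefficients lie in $U_n$, so the values vanish. By Vishik's theorem [V, Theorem 1.1], an additive operation from algebraic cobordism to an oriented cohomology theory is determined by its values on the $(\mathbb P^\infty)^r$. The operation is therefore zero. $\square$

## 4. Characteristic classes of finite coverings

### 4.1. Two lemmas on the transfer

For a finite covering $q$, write $q_!$ for the transfer in cohomology and $q_*$ for the direct image of vector bundles. The first lemma is a form of the integral Riemann–Roch theorem of Evens and Kahn [EK].

**Lemma 4.1.** *Let $q:Y\to X$ be a finite covering and $L$ a complex vector bundle on $Y$. With coefficients in $\mathbb Z_{(p)}$, the class*
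$$d(q,L)=s_n(q_*L)-q_!s_n(L)$$
*is annihilated by $p$.*

*Proof.* The class $d$ is natural, is additive over the components of $Y$, and vanishes for trivial coverings. For a composite we have
$$d(qq',L)=d(q,q'_*L)+q_!d(q',L).$$
We may assume $X$ connected. Pulling back to a covering of degree prime to $p$ is injective on cohomology, so we may also assume that the monodromy is a $p$-group. Each component of $Y$ is then a tower of regular coverings of degree $p$, and it suffices to treat one such covering $q$. It becomes trivial when pulled back along itself. Hence $q^*d=0$, and $pd=q_!q^*d=0$. $\square$

The space $X_k=B(S^1\wr\Sigma_k)$ carries a $k$-sheeted covering $q:Y_k\to X_k$ with a tautological line bundle $L$ on $Y_k$. The transfer gives a map from $X_k$ to the $k$-th component of $Q(\mathbb CP^\infty_+)$. This map is a homology isomorphism in a range of degrees tending to infinity with $k$; see [Se] and [KP].

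The classes $\kappa_n$ and $s_n(\mathrm{trf}\,T^a)$, for $n\geq 1$ and $a\in\mathbb Z$, are pulled back along $\omega\alpha$ from translation-invariant classes on $Q(\mathbb CP^\infty_+)$. On $X_k$ these restrict to $q_!(e(L)^n)$ and $s_n(q_*L^a)$, respectively. Identities and divisibility statements for them may therefore be checked on the $X_k$. In particular, Lemma 4.1 gives
$$p\,\big(s_n(\mathrm{trf}\,T^a)-a^n\kappa_n\big)=0\quad\text{in }H^{2n}(B;\mathbb Z_{(p)}).\tag{4.1}$$

The next lemma uses the transfer classes of Fulton and MacPherson [FM].

**Lemma 4.2.** *There is an additive map $\varphi:\mathrm{Sym}\to H^*(B\Gamma_\infty;\mathbb Z)$ taking each monomial $s_{n_1}\cdots s_{n_r}$ to $\kappa_{n_1}\cdots\kappa_{n_r}$.*

*Proof.* For a sequence $\lambda=(n_1,\dots,n_r)$ of positive integers, let $G_\lambda\subset\Sigma_r$ be its stabilizer. Put
$$M_\lambda=\sum x_{i_1}^{n_1}\cdots x_{i_r}^{n_r},$$
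summed over tuples of distinct indices. Then
$$M_\lambda\, s_n=M_{(n_1,\dots,n_r,n)}+\sum_{i=1}^rM_{(n_1,\dots,n_i+n,\dots,n_r)}.\tag{4.2}$$
Hence $M_\lambda=P_\lambda(s_1,s_2,\dots)$ for integer polynomials $P_\lambda$, and these span $\mathbb Z[s_1,s_2,\dots]$.

As $\lambda$ runs through the partitions, the elements $M_\lambda/|G_\lambda|$ form the monomial basis of $\mathrm{Sym}$. It thus suffices to show that $|G_\lambda|$ divides $P_\lambda(\kappa_1,\kappa_2,\dots)$, for we can then take $\varphi(M_\lambda/|G_\lambda|)$ to be any quotient.

We check this on $X_k$. Let $Y^{(r)}\to X_k$ be the covering by ordered $r$-tuples of distinct points in a fibre of $q$, with its line bundles $L_1,\dots,L_r$. The fibre product $Y^{(r)}\times_{X_k}Y_k$ is the disjoint union of $Y^{(r+1)}$ and $r$ copies of $Y^{(r)}$. So the transfers of the classes $\prod_ie(L_i)^{n_i}$ satisfy the recursion (4.2), and they represent the $P_\lambda(\kappa_1,\kappa_2,\dots)$.

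The group $G_\lambda$ acts freely on $Y^{(r)}$, and the bundle $\bigoplus_i L_i^{\oplus n_i}$ descends to the quotient. Its Euler class $\prod_ie(L_i)^{n_i}$ is therefore pulled back from the quotient, and the transfer of this class is divisible by $|G_\lambda|$. $\square$

### 4.2. Riemann–Roch up to torsion

Use the $K$-theory orientation in which the Euler class of $T$ is $1-\bar T$. Thus $\mathrm{trf}(x)=\pi_!((1-\bar T)x)$. Put
$$\zeta=\pi_!(1),\qquad\eta=\mathrm{trf}(T)\qquad\text{in }K(B).$$
Both classes are pulled back from $\Omega^\infty MT$. The Riemann–Roch theorem gives
$$s_n(\zeta)=\beta_n\kappa_n,\qquad s_n(\eta)=\kappa_n\qquad\text{in rational cohomology.}\tag{4.3}$$

For connected fibres of genus at least two, let $\mathcal H_1$ and $\mathcal H_2$ be the bundles of holomorphic 1-forms and of holomorphic quadratic differentials. The family index theorem gives
$$\zeta=1-\mathcal H_1^\vee,\qquad\eta=\mathcal H_1^\vee-\mathcal H_2^\vee-1.\tag{4.4}$$

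The following is a variant of Madsen's theorem [Ma, Theorem A].

**Lemma 4.3.** *In $H^{2n}(B\Gamma_\infty;\mathbb Z_{(p)})$, for $n\ge1$, the following hold.*

(i) *The class $\kappa_n-s_n(\eta)$ is annihilated by $p$.*

(ii) *If $n$ is odd and $(p-1)\mid(n+1)$, then $\kappa_n-\beta_n^{-1}s_n(\zeta)$ is annihilated by $p$ when $p$ is odd, and by 4 when $p=2$.*

(iii) *If $n$ is even and $p=2$, then $4s_n(\zeta)=0$.*

*Proof.* By Harer stability [Ha] we may work with a surface bundle over a finite complex. Part (i) is the case $a=1$ of (4.1).

Let $k>0$ be prime to $p$. The Riemann–Roch formula for the Adams operation $\psi^k$ gives, in $K(B)[1/k]$,
$$k\psi^k\zeta-\zeta=\pi_!\Big(\frac k{1+\bar T+\dots+\bar T^{k-1}}-1\Big)=\mathrm{trf}\,f(\bar T).$$
Here $f$ is a polynomial over $\mathbb Z[1/k]$, obtained by expanding in powers of the nilpotent element $1-\bar T$ and truncating at high order. Up to that order,
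$$f(e^{-x})=\frac k{1-e^{-kx}}-\frac1{1-e^{-x}},$$
in which the coefficient of $x^n/n!$ is $c=(k^{n+1}-1)\beta_n$. Applying $s_n$ and using (4.1), we get
$$p\,\big((k^{n+1}-1)s_n(\zeta)-c\,\kappa_n\big)=0.$$

For odd $p$, choose $k$ to generate $(\mathbb Z/p^2)^\times$. Under the hypothesis of (ii), $c$ is then a unit by (1.1). For $p=2$, choose $k=3$. If $n$ is odd, then $\nu_2(c)=1$. If $n$ is even, then $c=0$ and $\nu_2(3^{n+1}-1)=1$. Parts (ii) and (iii) follow. $\square$

## 5. Proof of Theorems 1.2 and 1.3

Fix a prime $p$. Put $H=H^*(B\Gamma_\infty;\mathbb Z_{(p)})$ and $\bar H=H/\mathrm{Torsion}$.

By (4.3), $\Lambda$ is the subring of $H^*_{free}(B\Gamma_\infty)$ generated by the Chern classes of $\zeta$ and $\eta$. By (4.4), it is equally the subring generated by those of $\mathcal H_1$ and $\mathcal H_2$. In particular $\Lambda_{(p)}\subset\bar H$.

### 5.1. Four types of Hopf subalgebra

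Let $m$ be prime to $p$. By (2.3), each of $\zeta$ and $\eta$ defines a ring map $W_m\to H$. We use these maps to construct Hopf subalgebras $C\subset\bar H$ that are contained in $\Lambda_{(p)}$. For odd $p$, note that $p^jm\equiv m$ modulo $p-1$.

**Type I: $p$ odd and $(p-1)\nmid(m+1)$.** The class $\eta$ gives a copy $C$ of $W_m$ with $w_j=\kappa_{p^jm}$.

**Type II: $p$ odd and $(p-1)\mid(m+1)$.** The class $\zeta$ gives a copy $C$ of $W_m$ with $w_j=\beta_n\kappa_n$, where $n=p^jm$. It comes with a ring map $f:C\to H$ lifting the inclusion into $\bar H$.

**Type III: $p=2$.** The map $W_m\to\bar H$ defined by $\zeta$ takes $w_0$ to $\tau_m=\beta_m\kappa_m$ and kills $w_j$ for $j\geq1$. By (2.4) it takes $\gamma_k$ to $\tau_m^k/k!$. We let $C=\mathrm{DP}[\tau_m]$.

**Type IV: $p=2$.** We construct a copy $C$ of $W_{2m}$ with $w_j=\kappa_{2^{j+1}m}/2$, together with a lift $f:C\to H$.

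Let $(a_0,a_1,\dots)$ be the Witt vector over $H$ defined by $\eta$, and put $a'=(a_1,a_2,\dots)$. For $n=2^{j+1}m$ we have
$$s_n(\eta)=s_m(\eta)^{2^{j+1}}+2w_j(a').$$
The polynomial $g_j=\frac12(2Y)^{2^{j+1}}\in\mathbb Z[Y]$ is divisible by $2^{j+1}$. By Dwork's lemma, the $g_j$ are therefore the ghost components of a Witt vector over $\mathbb Z[Y]$.

Substitute for $Y$ a class in $H$ whose double is $\kappa_m$; such a class exists by Theorem 1.1. Add the resulting Witt vector to $a'$. The sum defines a ring map $f:W_{2m}\to H$ with
$$2f(w_j)=s_n(\eta)-s_m(\eta)^{2^{j+1}}+\kappa_m^{2^{j+1}}.$$
By Lemma 4.3(i), the class $\kappa_n-2f(w_j)$ is annihilated by 2. We let $C$ be the image of $f$ in $\bar H$. It lies in $\Lambda_{(2)}$, because $\kappa_m/2$ is a multiple of $\tau_m$.

For odd $p$, each $m$ contributes one algebra, of type I or II. For $p=2$, each $m$ contributes two, one of type III and one of type IV. Every $\kappa_n$ lies in exactly one of these algebras, and each $C\otimes\mathbb Q$ is the polynomial ring on the $\kappa_n$ that it contains.

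### 5.2. Proof of Theorem 1.2

Multiplication defines a map of Hopf algebras
$$\bigotimes C\longrightarrow\bar H,\tag{5.1}$$
where the product runs over the algebras just listed. It is a rational isomorphism, and its image lies in $\Lambda_{(p)}$.

The primitives of the mod $p$ reduction of the source are spanned by the elements $w_j$ of the Witt factors and the elements $\tau_m$ of the divided power factors. There is exactly one such element in each degree $2n>0$, and it is a unit multiple of $\kappa_n/D_n$. By Theorem 2.2, its image in $\bar H\otimes\mathbb F_p$ is nonzero.

A map of connected graded coalgebras that is injective on primitives is injective. Thus (5.1) is injective modulo $p$. In each degree its source and target are free of the same finite rank, so (5.1) is an isomorphism. Hence $\Lambda_{(p)}=\bar H$ for every $p$, and $\Lambda=H^*_{free}(B\Gamma_\infty)$.

Finally, $H^*(BSp;\mathbb Z)$ is $\mathrm{Sym}$ with its degrees doubled. For $p=2$, formula (2.3) therefore identifies the tensor product of the factors of type IV with $H^*(BSp;\mathbb Z_{(2)})$. $\square$

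### 5.3. Proof of Theorem 1.3

Statement (a) implies (b) by Harer stability. Statement (b) implies (a) by Theorem 2.1 and translation invariance. Clearly (b) implies (c), and (c) is equivalent to (d) by Theorem 1.2.

It remains to show that (c) implies (b), and this can be done one prime at a time. We construct a $\mathbb Z_{(p)}$-linear map
$$\Phi:\bar H\to H$$
that takes every monomial in the $\kappa_n$ to the same monomial in $H$. If $P=Nx$ in $\bar H$, then $P=N\Phi(x)$ in $H$, as required.

Since (5.1) is an isomorphism, it suffices to construct $\Phi$ on each factor $C$, with $\Phi(1)=1$, and then multiply the resulting maps.

**Type I.** Restrict the map $\varphi$ of Lemma 4.2, localized at $p$, to $W_m$.

**Types II and IV.** For $\kappa_n\in C$, write $\kappa_n=c_nw_j$ in $C$. Then $\nu_p(c_n)=\nu_p(D_n)\ge1$. In $H$ we have
$$\kappa_n=c_nf(w_j)+t_n,\qquad p\,t_n=0,$$
by Lemma 4.3(ii) for type II and by construction for type IV. Theorem 1.1 shows that $t_n=c_n\epsilon_n$ for some $\epsilon_n\in H$.

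Both $t_n$ and $c_nf(w_j)$ are divisible by $p$. Hence all terms involving a $t_n$ vanish in a product of two or more kappa classes. So $f$ already has the desired value on monomials with at least two factors.

To correct its value on the single classes, let $\chi:C\to\mathbb Z_{(p)}$ be the ring map with $\chi(a_0)=1$ and $\chi(a_i)=0$ for $i>0$. Then $\chi(w_j)=1$ for all $j$. Define
$$\Phi(x)=f(x)+\chi(x)\epsilon_n$$
in each degree $2n$ for which $\kappa_n\in C$, and put $\Phi=f$ in all other degrees. Then $\Phi(\kappa_n)=\kappa_n$.

Suppose that a monomial $x\in C$ with at least two factors has the same degree as $\kappa_n=c_nw_j$. Then $j\ge1$, so $p\mid n$, and (1.1) gives $\nu_p(c_n)=1$. Thus $p^2\epsilon_n=0$. Since $p^2$ divides $\chi(x)$, we get $\Phi(x)=f(x)$, which is the desired value.

**Type III.** Put $c=\beta_m^{-1}$, so that $\kappa_m=c\tau_m$ in $C$ and $4\mid c$. By Theorem 1.1 we can choose $\Phi(\tau_m)\in H$ with $c\,\Phi(\tau_m)=\kappa_m$. For $k\ge2$ put
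$$\Phi(\tau_m^k/k!)=\gamma_k(\zeta),$$
the image of $\gamma_k$ under the map $W_m\to H$ defined by $\zeta$.

The class $\kappa_m-c\,s_m(\zeta)$ is annihilated by 4, by Lemma 4.3(ii), and is divisible by 4, by Theorem 1.1. It follows that $\kappa_m^k=c^ks_m(\zeta)^k$ for $k\ge2$. By (2.4) and Lemma 4.3(iii), the class $s_m(\zeta)^k-k!\,\gamma_k(\zeta)$ is annihilated by 4. Therefore
$$\kappa_m^k=c^kk!\,\gamma_k(\zeta)=\Phi(\kappa_m^k)\quad\text{in }H.$$
This completes the construction of $\Phi$. $\square$

*Proof of Corollary 1.4.* By Theorem 1.3 we may compute in the tensor product (5.1). In a Witt factor, a monomial in the $w_j$ reduces modulo $p$ to a power of $a_0$, and so is indivisible. In $\mathrm{DP}[\tau_m]$, the element $\tau_m^k$ is $k!$ times a basis element. The formula follows. $\square$
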